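\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\si}{\sigma}
\newcommand{\bg}{\bar g}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Sc}{\operatorname{Sc}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\epf}{\quad$\square$\medskip}

\begin{document}

\title[PE metrics of arbitrary topology]{Compact Poincar\'e-Einstein manifolds of arbitrary topology in dimensions five and higher}
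\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every compact connected manifold of dimension at least five, with non-empty boundary, carries a Poincar\'e-Einstein metric. The metric is built one handle at a time, and the main problem is to attach handles of codimension one. We show that a closed manifold which is locally close to certain solvable Lie groups is approximately the neck of a two-sided Poincar\'e-Einstein manifold, and that the linearised Einstein equations there can be solved with uniform bounds if the conformal infinity is free to vary. We then produce such necks which contain arbitrarily large hyperbolic balls and embed in a sphere as hypersurfaces with simply connected complementary regions.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact manifold of dimension $d=n+1$ with non-empty boundary, and let $\si$ be a defining function for $\partial X$. A metric $g$ on the interior is Poincar\'e-Einstein (PE) if $\Ric(g)=-ng$ and $\si^2g$ extends to a metric on $X$. The conformal class induced on $\partial X$ is the conformal infinity. Such metrics entered conformal geometry through the work of Fefferman and Graham \cite{FG}, and they are the classical backgrounds of the AdS/CFT correspondence. The first global question about them is which manifolds $X$ carry one. This is the conformally compact form of a question in Besse's book \cite{Be}: does every closed manifold of dimension at least five admit an Einstein metric?

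The known examples have rather special topology. There are the convex cocompact hyperbolic manifolds, explicit bundle metrics, the Dehn fillings of \cite{AnD}, and the conformally K\"ahler examples of \cite{LL}. Gover and Leitner \cite{GL} obtain compact PE manifolds from special Einstein products, and determine which of their product collars can be compactified. Known metrics can be perturbed \cite{GrL,Bi,Le}, and on the four-ball positive conformal classes can be filled by degree theory \cite{An,MWYZ}. Mazzeo and Pacard \cite{MP} construct boundary connected sums, and ask about surgeries along submanifolds of positive dimension. In the other direction, there are obstructions once the conformal infinity is prescribed \cite{GH}, or is required to have non-negative Yamabe constant \cite{WY,CG}.

Here we show that the topology of $X$ alone is never an obstruction.

\begin{theorem}\label{main}
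Every compact connected smooth manifold of dimension $d\geq5$ with non-empty boundary carries a Poincar\'e-Einstein metric with smooth conformal infinity.
\end{theorem}

\noindent The manifold need not be orientable, and its boundary need not be connected. The metric has the usual polyhomogeneous expansion at infinity, so the compactification is smooth for $d$ even and of class $C^{n-1}$ for $d$ odd. The following are special cases.

\begin{corollary}\label{cor}
Let $n\geq 4$.
\begin{enumerate}
\item Every closed connected $(n+1)$-manifold, with an open ball removed, carries a PE metric.
\item For every closed connected $n$-manifold $M$, for instance the sphere or the torus, $M\times[0,1]$ carries a PE metric.
\item A closed $n$-manifold, connected or not, is the boundary of a connected PE manifold if and only if it is null-cobordant.
\end{enumerate}
\end{corollary}

\noindent The metrics in (2) are Euclidean wormholes for the vacuum equations. The standard vacuum wormholes require $M$ to be negative Einstein \cite{MM}, and those with spherical or toral boundary in \cite{MS} are supported by matter fields. By \cite{WY,CG} the boundary components in (2) have negative Yamabe constant.

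We attach the handles of $X$ in turn. A handle of codimension at least two can be given a slowly varying black hole metric. This is done in Section \ref{glue}. A handle $D^n\times[-1,1]$ of codimension one is different, since it has conformal infinity on both sides. Its natural model is a \emph{wall} $N\times[-1,1]$, whose \emph{neck} $N\times\{0\}$ has negative Ricci curvature. To join a wall to a given PE manifold we puncture $N$ inside a very large hyperbolic ball. To cancel the topology of $N$ afterwards, using handles of lower index only, we need $N$ to embed in $S^{n+1}$ with simply connected complementary regions. We know of no hyperbolic manifolds with both properties in high dimensions.

Three steps get around this. In Section \ref{walls} we show that the neck need not be Einstein: it is enough that it be locally close to a compact family of homogeneous spaces, each the neck of an exact wall. In Section \ref{deform} we find such a family which leads from any product of hyperbolic spaces to $\HH^n$, and use it to insert a large hyperbolic ball into the product. In Section \ref{closed} we construct compact quotients of products of $\HH^2$ and $\HH^3$ which contain large balls and embed in the sphere as required.

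Several ideas are borrowed. Letting the conformal infinity vary in order to remove a cokernel is due to Anderson, see \cite{An,MP}; we need a uniform version, which we obtain from a Runge type approximation. Slow variation of a model metric goes back to Gromov and Thurston \cite{GT}, and black holes with hyperbolic horizon are used for gluing in \cite{FP}. The analogue of Theorem \ref{main} for the inequality $\Ric<0$ is due to Lohkamp \cite{Lo}. Our quotients are modelled on surfaces isogenous to a product \cite{Ca}.

We have no control of the conformal infinity, and the argument does not apply when $d=4$. From now on $d=n+1\geq5$.

\section{Compactifications, special Einstein products and gluing}\label{glue}

\subsection{The linearised problem}
We write $\Delta=\nabla^*\nabla$, $E(g)=\Ric(g)+ng$ and $\beta=\delta+\frac12d\tr$. Then $\beta E(g)=0$, and $2\beta\delta^*=\Delta-\Ric$ on $1$-forms. Let $E'$ be the linearisation of $E$, and put $\cL=E'+\delta^*\beta$. Up to terms of order zero bounded by a multiple of $|E(g)|$, we have $2\cL=\Delta-2\mathring R$. The largest eigenvalue of $\mathring R$ on symmetric $2$-tensors is denoted $\fr$; in curvature $-1$ it is $1$.

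Fix $\mu=3/4$ and $\alpha\in(0,1)$. A \emph{structure} on $X$ consists of a smooth metric $\bg$ on $X$, a smooth defining function $\si$ with $|d\si|_{\bg}=1$ on $\partial X$, and a metric
$$
g=\si^{-2}\bg+O(\si^\mu)
$$
on the interior. Estimates such as this refer to $g$-norms and include covariant derivatives. It is a \emph{PE structure} if $E(g)=0$. Biquard and Herzlich \cite[Th\'eor\`eme 1]{BH} prove that an Einstein metric which approaches $\si^{-2}\bg$ at a positive rate in $C^{1,\alpha}$, with $\bg$ smooth, has a polyhomogeneous expansion after a change of coordinates fixing the boundary (cf.\ \cite{CDLS}). So for Theorem \ref{main} it suffices to find a PE structure.

A sequence of structures on manifolds $X_i$ is \emph{uniform} if the following hold with constants independent of $i$.
\begin{itemize}
\item There are local diffeomorphisms from the unit ball or half-ball to $X_i$, in which $\bg$, $\bg^{-1}$ and $\si$ are bounded in $C^3$, such that the images of the balls of half the radius cover $X_i$.
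\item $\si$ is comparable to the minimum of $1$ and the $\bg$-distance to $\partial X_i$.
\item $g$ is uniformly equivalent to $\si^{-2}\bg$, and the difference is bounded in $C^3_\mu$.
\end{itemize}
Here $C^{l,\alpha}_\nu=\si^\nu C^{l,\alpha}$, with H\"older norms taken on $g$-balls of fixed size in these charts. The charts need not be injective, so no bound on the injectivity radius is involved. We write $o(1)$ for quantities that tend to zero as $i\to\infty$, and ``$E\to0$'' for convergence in $C^{0,\alpha}_\mu$. The formula
\begin{equation}\label{conf}
E(\si^{-2}\bg)=\Ric(\bg)+(n-1)\si^{-1}\bar\nabla^2\si-\si^{-1}(\bar\Delta\si)\bg+n\si^{-2}(1-|d\si|^2_{\bg})\bg
\end{equation}
shows that $E(\si^{-2}\bg)=O(\si)$ uniformly. As $\mu<1$, this term tends to zero in $C^{0,\alpha}_\mu$ as soon as it does so uniformly on each set $\{\si\geq\si_0\}$.

Let $\cK$ be the space of tensors $k=\si^{-2}\bar k$, where $\bar k$ is smooth on $X$ and $\bar k(\bar\nabla\si,\cdot)=0$ along $\partial X$, with the $C^3$ norm of $\bar k$. These are our variations of the conformal infinity. By \eqref{conf} the operator
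$$
\cD:\cK\oplus C^{2,\alpha}_\mu\to C^{0,\alpha}_\mu,\qquad \cD(k,h)=E'(k)+\cL h,
$$
is bounded. We call a bounded linear map $G$ in the opposite direction \emph{regular} if its first component is continuous into $C^\infty(X)$. A \emph{right inverse} is a regular $G$ with $\cD G=1$. A PE structure that has one is \emph{unobstructed}.

\begin{lemma}\label{pert}
Let $X_i$ be a uniform sequence with $E\to0$. Suppose there are uniformly bounded regular maps $G_i$ with $\|\cD G_i-1\|\leq\frac12$. Then for large $i$, $X_i$ carries an unobstructed PE structure.
\end{lemma}

\pf The map $G=G_i(\cD G_i)^{-1}$ is a uniformly bounded right inverse. Put
$$
\Phi(k,h)=E(g+k+h)+\delta^*_{g+k+h}\beta_{g+k}h .
$$
By \eqref{conf}, $\Phi$ takes values in $C^{0,\alpha}_\mu$ and has uniformly bounded second derivative near $0$. Also $\Phi(0)=E(g)$ and $D\Phi(0)=\cD$. So $f\mapsto f-\Phi(Gf)$ is a contraction of a small ball, and we get a zero $(k,h)=o(1)$ of $\Phi$. The tensor $k$ is smooth, and by ellipticity all derivatives of $h$ are $O(\si^\mu)$. The metric $g'=g+k+h$ has negative Ricci curvature, and by the Bianchi identity $\omega=\beta_{g+k}h$ satisfies $(\Delta-\Ric)\omega=0$ for $g'$. As $\omega$ decays, it vanishes, and $E(g')=0$. The operator $\cD$ of $g'$ is $o(1)$-close to that of $g$, so it too has a right inverse.
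\epf

Throughout we fix $p=n-\frac9{10}$. Note that $p>n-1$ and $p(n-p)>2$.

\begin{lemma}\label{barrier}
Let $X_i$ be a uniform sequence with $E\to0$, and let $i$ be large.
\begin{enumerate}
\item Suppose that on an open set $U_i$ we have, with $c>0$ fixed,
\begin{equation}\label{bar}
(\Delta-2\fr)\si^p\geq c\,\si^p .
\end{equation}
Then $\cL h=f$ has a solution on $U_i$, linear in $f$, with $\|h\|_{C^{2,\alpha}_\mu}\leq C\|f\|_{C^{0,\alpha}_\mu}$ at distance at least $1$ from $\partial U_i$.
\item There is a function $V=V(\si)$, independent of $i$ and zero for small $\si$, such that $\cL+V:C^{2,\alpha}_\mu\to C^{0,\alpha}_\mu$ has a uniformly bounded inverse.
\end{enumerate}
\end{lemma}

\pf As $\si\to0$ we have, uniformly, $\fr\to1$ and $\si^{-\mu}\Delta\si^\mu\to\mu(n-\mu)\geq\frac{39}{16}$. So $(\Delta-2\fr)\si^\mu\geq\frac14\si^\mu$ where $\si\leq\si_0$. Hence $\si^p+\varepsilon\si^\mu$ is a strict supersolution comparable to $\si^\mu$ in case (1), for small fixed $\varepsilon$. In case (2) so is $\si^\mu$, if $V\geq0$ is large on $\{\si\geq\si_0\}$. Solve Dirichlet problems on an exhaustion, and apply Kato's inequality, the maximum principle and the Schauder estimates.
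\epf

\subsection{Funnels}
Let $(D^m,g_D)$ be hyperbolic, with $0\leq m\leq n$, and let $\si$ be the height function on the unit hemisphere $S^{d-m}_+$. Then
\begin{equation}\label{sep}
\si^{-2}(g_D+g_{S^{d-m}_+})
\end{equation}
is hyperbolic. It is one half of a special Einstein product in the sense of \cite[\S3.2]{GL}. For this metric $\si^{-p}\Delta\si^p=p\big(d-m+(m-1-p)(1-\si^2)\big)>2$, so \eqref{bar} holds. Taking $m=0$, we see that the hyperbolic ball is unobstructed.

Now let $X$ carry a PE structure, and let $S\subset\partial X$ be the attaching sphere of an $m$-handle, $1\leq m\leq n$. Use the $\bg$-distance $x$ to $\partial X$, and coordinates $y\in\RR^{n-m+1}$ normal to $S$ that are orthonormal along $S$ and compatible with its framing. Near $S$,
$$
g=x^{-2}\big(dx^2+|dy|^2+\gamma_S+O(|y|)\big)+O(x^\mu).
$$
Put $e^{-t}=|(x,y)|$, and near $S$ replace $\si$ by $xe^t$ and $\bg$ by $e^{2t}\bg$. As $t\to\infty$ the structure approaches the \emph{funnel}
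\begin{equation}\label{funnel}
\si^{-2}\big(dt^2+e^{2t}\gamma_S+g_{S^{d-m}_+}\big).
\end{equation}
More precisely, the compactified metrics differ by $O(e^{-t})$, and the remainder is $O(e^{-\mu t}\si^\mu)$. For large $t$, \eqref{funnel} is locally close to \eqref{sep}. This stays true if $\gamma_S$ varies slowly with $t$.

Choose $T_i\to\infty$. Pass from $g$ to \eqref{funnel} by a cut-off on $T_i\leq t\leq T_i+1$. Then deform $\gamma_S$ linearly to the unit round metric on $T_i+1\leq t\leq 2T_i$. We call the result the \emph{prepared funnel}. It is uniform, it has $E\to0$, and it satisfies \eqref{bar} for $t\geq T_0$, with $T_0$ independent of $i$.

\begin{proposition}\label{patch}
Let $X$ be unobstructed. Let $X_i$ be a uniform sequence with $E\to0$, obtained by closing off the prepared funnel beyond $t=2T_i$. Suppose the part of $X_i$ beyond $t=T_0$ is a union $U_i\cup V_i$ with the following properties.
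\begin{enumerate}
\item $U_i$ contains $\{T_0<t<2T_i\}$, and \eqref{bar} holds on $U_i$.
\item Either $V_i$ is empty, or it is isomorphic to an open part of $W_i$, where $W_i$ is a uniform sequence with uniformly bounded right inverses. In the second case $U_i\cap V_i$ is a segment of funnel whose length in $t$ tends to infinity.
\end{enumerate}
Then for large $i$, $X_i$ carries an unobstructed PE structure.
\end{proposition}

\pf Fix a large $\Lambda$. Take a partition of unity $\chi_X+\chi_U+\chi_V=1$ by functions of $t$. Let the first transition take place near $t=T_0+2\Lambda$, and the second in the middle of $U_i\cap V_i$. Choose $\psi_U$ and $\psi_V$, supported well inside $U_i$ and $V_i$, equal to $1$ on the supports of $\chi_U$ and $\chi_V$, and with $t$-derivatives $O(1/\Lambda)$. Choose $\psi_X$ equal to $1$ for $t\leq T$ and to $0$ for $t\geq2T$, with derivatives $O(1/T)$. Put
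$$
G_i=\psi_XG_X\chi_X+\psi_UG_U\chi_U+\psi_VG_V\chi_V ,
$$
where $G_X$ and $G_V$ are the given right inverses, and $G_U$ comes from Lemma \ref{barrier}(1).

The norms of $X_i$ are bounded by those of $X$, and the two are equivalent on the support of $\chi_X$. So $G_X\chi_X$ has norm at most $C(\Lambda)$. The operator $\cD G_i-1$ consists of commutators with the $\psi$'s. Since $|\nabla t|=O(\si)$, these map $\cK$, as well as $C^{2,\alpha}_\mu$, into $C^{0,\alpha}_\mu$. Hence $\|\cD G_i-1\|\leq C/\Lambda+C(\Lambda)/T$. Choose $\Lambda$, then $T$, then $i$, and apply Lemma \ref{pert}.
\epf

\subsection{Handles of codimension at least two}

\begin{proposition}\label{low}
If $X$ carries an unobstructed PE structure, so does the result of attaching a handle of index $m$, where $1\leq m\leq n-1$.
\end{proposition}

\pf We apply Proposition \ref{patch} with $V_i$ empty. If $m=1$ the two funnels are cylinders of the form \eqref{sep}, and we simply join them.

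Let $m\geq2$ and $j=n-1-m$. For a metric $g_D$ of constant curvature $-\kappa\in[-1,0]$ and dimension $m$, the black hole metric
$$
g_Z=\frac{d\varrho^2}{Q}+Q\,d\theta^2+\varrho^2g_D,\qquad Q=\varrho^2-\kappa-c\varrho^{1-m},
$$
has $\Ric=-(m+1)g_Z$. Let $\varrho_+\in(0,1]$ solve $(m+1)\varrho_+^2-(m-1)\kappa=2\varrho_+$, and choose $c$ so that $Q(\varrho_+)=0$. Then $g_Z$ is smooth on $D\times\RR^2$ with $\theta$ of period $2\pi$. We have $c\geq0$, because $(m-1)(\varrho_+^2-\kappa)=2\varrho_+(1-\varrho_+)$. So $\nu=c\varrho^{-m-1}$ lies in $[0,1]$.

Let $z$ be the distance from a point of $\HH^j$. The metric
\begin{equation}\label{bh}
g_{\HH^j}+\cosh^2\!z\;g_Z,\qquad \si=(\varrho\cosh z)^{-1},
\end{equation}
has $E=0$, and for $\kappa=1$ it is \eqref{sep}. The Weyl part of the sectional curvature of $g_Z$ is $\frac12m(m-1)\nu$ on the $(\varrho,\theta)$-plane, $\nu$ on planes tangent to $D$, and $-\frac12(m-1)\nu$ on mixed planes. With $\nu'=\nu\sech^2z$, one finds for \eqref{bh}
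$$
2\fr=2+(m-1)(m+2)\nu',\qquad
\frac{\Delta\si^p}{\si^p}=p(n-p)+p^2\nu'+p(p+1-m)\kappa\si^2 .
$$
Drop the last term, which is non-negative. What remains of $\si^{-p}(\Delta-2\fr)\si^p$ is affine in $\nu'$. It equals $p(n-p)-2>0$ at $\nu'=0$, and $pn-m(m+1)>0$ at $\nu'=1$. So \eqref{bar} holds.

Now continue $dt^2+e^{2t}g_{S^{m-1}}$ beyond $t=2T_i$ as $dt^2+J(t)^2g_{S^{m-1}}$, with $J'/J$ decreasing slowly from $1$ to $0$. Cap the resulting wide cylinder by a smoothed hemisphere. This gives a disc $(D,g_D)$ whose curvature is $o(1)$-close to a slowly varying function $-\kappa\in[-1,0]$. Over it use \eqref{bh}. Here the planes $\RR^2$ for different $\kappa$ are identified smoothly, and by the coordinates $(\varrho,\theta)$ where $\varrho\geq2$.

It remains to check the compactification near $\varrho=\infty$. With $\zeta=1/\varrho$ and $P=1-\kappa\zeta^2-c\zeta^{m+1}$, it is
$$
g_D+P\,d\theta^2+P^{-1}d\zeta^2+\zeta^2g_{S^j_+}.
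$$
Regard $\zeta$ as the radial coordinate on a half-space $\RR^{j+1}_+$, so that $\si$ is the last linear coordinate. Only the term $c\zeta^{m+1}$ can fail to be smooth. Cut it off for $\zeta\leq1/i$. As $m+1\geq3$, this keeps a uniform $C^3$ bound and changes the metric by $o(1)$ in $C^2$. We obtain a uniform sequence with $E\to0$, and \eqref{bar} holds beyond $t=T_0$.
\epf

\section{Walls}\label{walls}

\subsection{Admissible necks}
An \emph{admissible neck} is a simply connected $n$-dimensional Lie group with a left-invariant metric $g_0$ having two properties. First, $\Ric(g_0)<0$ and $\Sc(g_0)=-n(n-1)$. Second, there are left-invariant metrics $g_r=g_{-r}$, $r\in\RR$, such that $E(dr^2+g_r)=0$ and
\begin{equation}\label{ah}
\sech^2r\;g_r=\gamma+O(e^{-2|r|})
\end{equation}
for some metric $\gamma$, together with all $r$-derivatives. The Einstein equations determine the Taylor series of $g_r$, and $g_r$ is analytic in $r$. So $g_r$ is determined locally by the Riemannian metric $g_0$. The basic example is $\HH^n$, with $g_r=\cosh^2r\,g_0$.

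A \emph{compact family} $\cA$ of admissible necks is one parametrised by a compact space, so that the structure constants in an orthonormal basis and the metrics $g_r$ vary continuously, and \eqref{ah} is uniform. Fix $\rho>0$ so small that the members of $\cA$, in normal coordinates, extend holomorphically to the complex ball of radius $10\rho$ with uniform bounds. Let $B$ be the real ball of radius $5\rho$. A complete manifold $N$ is \emph{$\varepsilon$-modelled} on $\cA$ if, for each $q\in N$, the metric $\exp_q^*g_N$ is within $\varepsilon$ in $C^{\lfloor1/\varepsilon\rfloor}(B)$ of some member of $\cA$ in normal coordinates.

\begin{theorem}\label{wall}
Let $\cA$ be a compact family containing $\HH^n$, and let $N_i$ be closed manifolds, $\varepsilon_i$-modelled on $\cA$, with $\varepsilon_i\to0$. Then the manifolds $W_i=N_i\times[-1,1]$ carry a uniform sequence of structures with $E\to0$, and for large $i$ these have uniformly bounded right inverses. Over the part of $N_i$ at distance more than $10\rho$ from any point where the curvature is not $-1$, the structure is \eqref{sep} with $m=n$.
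\end{theorem}

We first define the structures. Since $N_i$ may be collapsed, we use an integral in place of a partition of unity. For each $q$ choose, measurably, a model and normal coordinates as in the definition, taking $\HH^n$ wherever the match is exact. Let $\chi\geq0$ be a radial bump function supported in the ball of radius $\rho$. For a tensor $u$ with compact support in $B$, let $q_*u$ be its push-forward by $\exp_q$, summed over preimages. Reversing geodesics shows that $w=\int q_*\chi\,dq$ is given by
$$
w(x)=\int_{T_xN_i}\chi(v)\operatorname{Jac}(\exp_x)(v)\,dv .
$$
So $w$ is bounded above and below, with bounded derivatives. For the same reason $(u_q)\mapsto\int q_*u_q\,dq$ is uniformly bounded in $C^l$ norms. Every tensor $F$ on $N_i$ decomposes as
\begin{equation}\label{pou}
F=\int q_*\big(\chi\exp_q^*(F/w)\big)\,dq .
\end{equation}

Let $g_r^q$ be the metrics of the model at $q$, and put
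$$
g_r=w^{-1}\int q_*(\chi g_r^q)\,dq,\qquad g=dr^2+g_r,\qquad \si=\sech r .
$$
In the limit $i\to\infty$, models at nearby points become locally isometric, and so their families $g_r^q$ agree. By compactness of $\cA$ it follows that in each chart $g$ is close to the wall of the model: the metrics $\gamma$ in \eqref{ah} differ by $o(1)$, and the remainders by $o(1)\si$, in every $C^l$. With $\bg=\si^2dr^2+\gamma$ we get a uniform sequence, and $E(g)=o(1)$ in $C^l_1$ for every $l$.

\subsection{An approximate Cauchy problem}
Write $\hat e=e-\frac12(\tr e)g$ for the trace reversal of $e$, and $\cG k=\widehat{E'(k)}$. We use the index $0$ for the $r$-direction and $T$ for directions tangent to $N_i$. If $A$ is the shape operator of a level set of $r$, and $H=\tr A$, then
\begin{align}
\hat E_{00}&=\tfrac12\big(H^2-|A|^2-\Sc(g_r)-n(n-1)\big),\qquad \hat E_{0T}=\dv A-dH,\label{constr}\\
\hat E_{TT}&=\Ric(g_r)-A'-HA+\big(H'+\tfrac12(H^2+|A|^2-\Sc(g_r)-n(n-1))\big)\mathrm{Id}.\label{evol}
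\end{align}
The Cauchy problem for \eqref{evol} is ill-posed. But its linearisation can be solved approximately, with bounds depending only on the accuracy.

\begin{lemma}\label{runge}
Let $\eta>0$ and $0<r_1<r_2$. For each tangential tensor $F$ supported in $r_1\leq r\leq r_2$ there is a tangential tensor $k$, linear in $F$ and zero for $r\leq r_1/2$, such that
$$
\|(\cG k)_{TT}-F\|_{C^3_\mu}\leq(\eta+o(1))\|F\|_{C^4}.
$$
Moreover $k=K+k'$, where $K\in\cK$ depends regularly on $F$, and $\|K\|_\cK+\|k'\|_{C^5_1}\leq C(\eta,r_1,r_2)\|F\|_{C^4}$.
\end{lemma}

\pf Work first on the wall of a model, in normal coordinates $y$, and write $k=e^{2r}u$. At $A=\mathrm{Id}$, the terms of \eqref{evol} involving $A$ linearise to $-(\partial_r+n)(\dot A-\dot H\,\mathrm{Id})$. The map $\dot A\mapsto\dot A-\dot H\,\mathrm{Id}$ is invertible. So by \eqref{ah} the equation $(\cG k)_{TT}=F$ is equivalent to
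\begin{equation}\label{ck}
u''+Mu'+e^{-2r}Pu=\tilde F .
\end{equation}
Here $\tilde F$ is an algebraic transform of $F$, the matrix $M$ is $n+O(e^{-2r})$, and $P$ is of second order in $y$. The coefficients are holomorphic in $y$, with bounds uniform in $r$.

Put $\tau=1-e^{-r}$. The forward Green function $\Gamma$ of $\partial_r^2+M\partial_r$ satisfies $|\Gamma(r,r')|\leq C\min(1,r-r')$, and so
$$
|\Gamma(r,r')|\,e^{-2r'}dr'\leq C(\tau-\tau')\,d\tau' .
$$
Solve \eqref{ck} by iteration, with zero initial data, on a $\tau$-interval of length $4\ell$. By Cauchy's estimates the $j$-th term at a real point $y$ is at most $(Cj^2/\rho^2)^j(4\ell)^{2j}/(2j)!$ times the supremum of the first term on the complex ball of radius $\rho/4$ about $y$. Fix $\ell$, depending only on $\cA$, so that this series converges. This applies also to an interval ending at $\tau=1$. In that case $u=u_\infty+O(e^{-2r})$, with $u_\infty$ analytic.

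Suppose now that $F$ is supported in $|y|\leq\rho$, and in the first half of such a $\tau$-interval. Convolve $\tilde F$ in $y$ with the Gaussian of variance $s$. The result is entire, and differs from $\tilde F$ by $O(\sqrt s)\|F\|_{C^4}$ in $C^3$. It is $O(e^{-c/s})$ on the complex ball of radius $\rho/4$ about any real $y$ with $|y|\geq2\rho$. So the solution $u$ is $O(e^{-c/s})$ for $2\rho\leq|y|\leq3\rho$, and cutting it off there makes an error $O(e^{-c/s}e^{-2r})$. If the interval does not end at $\tau=1$, cut $u$ off in its last quarter as well. This produces a new source, supported in that quarter. It is not small, but its $C^4$ norm is at most $C(s)\|F\|_{C^4}$.

On $W_i$, decompose a source by \eqref{pou}, apply this construction in each chart, and integrate the push-forwards. Replacing the model by $g$ costs $o(1)C(s)$ in $C^3_\mu$. Finally, split $F$ into pieces with short support in $\tau$, and treat them in increasing order of $\tau$, adding each new source to the later pieces. There are boundedly many steps, and on an interval ending at $\tau=1$ no new source arises. At each step choose $s$ so small, in terms of the constants from the earlier steps, that the errors sum to at most $\eta$. The limits $u_\infty$ are smooth, and we let $K$ be $e^{2r}$ times their sum, cut off near the neck.
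\epf

\subsection{Proof of Theorem \ref{wall}}
It suffices to find uniformly bounded regular maps $G_i$ with $\|\cD G_i-1\|\leq\frac12$. Let $\|f\|_{C^{0,\alpha}_\mu}\leq1$, and fix a large integer $l$. All choices below are linear in $f$. Since $\Ric(g)=-ng+o(1)$, the maximum principle shows that $\beta\delta^*$ is uniformly invertible on the spaces of weight $\mu$ and $1$. (Constants are barriers globally, and $\si^\mu$, $\si$ are barriers near the boundary.)

\emph{Step 1: the source may be taken smooth and closed.} With $V$ as in Lemma \ref{barrier}(2), we have $f=\cL(\cL+V)^{-1}f+V(\cL+V)^{-1}f$. Iterating gives $f=\cL h_1+f_1$, where $h_1$ is bounded in $C^{2,\alpha}_\mu$, and $f_1$ is bounded in $C^{l+2}$ and supported in a fixed range of $r$. Solve $\beta\delta^*\xi=\beta f_1$. Then $f_2=f_1-\delta^*\xi$ is bounded in $C^l_1$, and $\dv\hat f_2=0$.

\emph{Step 2: the constraints on the neck.} At $r=0$ we have $A=0$. Take tangential Cauchy data $k(0)=\varphi g_0$, and choose $k'(0)=2\dot A$ so that
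$$
\dot A-(\tr\dot A)g_0=\delta^*\omega-\tfrac12(\tr\delta^*\omega)g_0
$$
for a $1$-form $\omega$ on $N_i$. The linearisations of \eqref{constr} are then
$$
-\tfrac12\big((n-1)\Delta-\Sc(g_0)\big)\varphi\qquad\text{and}\qquad-\tfrac12\big(\Delta-\Ric(g_0)\big)\omega .
$$
Both operators are uniformly invertible by the maximum principle, because $\Ric(g_0)$ is uniformly negative. So we can make these expressions equal to $(\hat f_2)_{00}$ and $(\hat f_2)_{0T}$ on the neck. The evolution equation determines further Taylor coefficients of $k$. We obtain a tangential $k_0$, supported in $|r|\leq1$ and bounded in $C^8$ if $l$ is large, with the following properties. On the neck, the normal components of $\hat f_2-\cG k_0$ are $o(1)$, and its tangential part $F$ vanishes there to fourth order.

\emph{Step 3: evolution.} Let $\eta>0$. Cutting $F$ off where $|r|$ is very small or very large changes it by at most $\eta$ in $C^3_\mu$, since $\mu<1$. Apply Lemma \ref{runge} on each side of the neck, with a sufficiently small tolerance, and add $k_0$. We get $k=K+k'$, bounded by $C(\eta)$, such that $e=\hat f_2-\cG k$ satisfies
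$$
\|e_{TT}\|_{C^3_\mu}\leq2\eta+o(1).
$$
The normal components of $e$ are $o(1)$ on the neck. By the linearised Bianchi identity and $E(g)=o(1)$, we have $\dv e=o(1)$ in $C^2_\mu$. In components,
\begin{align*}
(\dv e)_T&=\nabla_re_{0T}+(H+A)e_{0T}+\dv_{g_r}e_{TT},\\
(\dv e)_0&=\partial_re_{00}+He_{00}+\dv_{g_r}e_{0T}-\langle A,e_{TT}\rangle .
\end{align*}
This is a triangular system of ordinary differential equations for $e_{0T}$ and $e_{00}$. Its homogeneous solutions decay like $\si^{n+1}$ and $\si^n$. Integrating from the neck gives $\|e\|_{C^1_\mu}\leq C\eta+o(1)$, with $C$ independent of $\eta$.

\emph{Step 4: the gauge.} Solve $\beta\delta^*\xi'=\xi-\beta k'$, and put $h_2=k'+\delta^*\xi'$. The tensor $E'(\delta^*\xi')$ is a Lie derivative of $\frac12E(g)$, so it is $o(1)$. Thus $\cL h_2=E'(k')+\delta^*\xi+o(1)$, and
$$
\|\cD(K,h_1+h_2)-f\|_{C^{0,\alpha}_\mu}\leq C\eta+o(1).
$$
Fix $\eta$ with $C\eta<\frac14$, and put $G_if=(K,h_1+h_2)$.
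\epf

\section{From products to hyperbolic space}\label{deform}

In this section we normalise Einstein metrics by $\Ric=-g$. We call a metric admissible if its multiple of scalar curvature $-n(n-1)$ is an admissible neck, and we use ``$\varepsilon$-modelled'' for the unnormalised metrics as well.

\subsection{A family of admissible necks}
Let $l\geq2$. Let $M$ be a product of hyperbolic spaces, possibly a point, of dimension $n-l-2$ and with $\Ric=-\kappa g_M$. We regard $M$ as a solvable group. Consider the Lie algebra with orthonormal basis $S,T,X_1,\dots,X_l$ and brackets
\begin{gather*}
[S,T]=a_0T,\qquad [S,X_j]=a_jX_j,\qquad [T,X_j]=b_jX_j\quad(j\geq3),\\
[T,X_1]=b_1X_1+\lambda_1X_2,\qquad [T,X_2]=b_2X_2+\lambda_2X_1 .
\end{gather*}
We require $a\neq0$, $a_j\geq0$, $\lambda_j\geq0$, $b_1=b_2$ and $\sum b_j=0$, and one of the following:
\begin{enumerate}
\item[(I)] $a_0=0$ and $a_1=\dots=a_l$;
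\item[(II)] $b=0$, $\lambda_2=0$, and $a_2=a_0+a_1$ unless $\lambda_1=0$.
\end{enumerate}
Let $\mathsf S$ be the product of $M$ with the corresponding group. Put $\bar a=a_0+\dots+a_l$. The Ricci tensor is diagonal, with entries $-\kappa$ on $M$ and
\begin{equation}\label{ricci}
\begin{gathered}
\Ric_S=-|a|^2,\qquad \Ric_T=-a_0\bar a-|b|^2-\tfrac12(\lambda_1+\lambda_2)^2,\\
\Ric_{1}=-a_1\bar a-\tfrac12(\lambda_1^2-\lambda_2^2),\qquad \Ric_{2}=-a_2\bar a+\tfrac12(\lambda_1^2-\lambda_2^2),
\end{gathered}
\end{equation}
and $\Ric_j=-a_j\bar a$ for $j\geq3$. Hence
$$
-\Sc=(n-l-2)\kappa+|a|^2+\bar a^2+|b|^2+\tfrac12(\lambda_1+\lambda_2)^2 .
$$
Let $\Pi$ be the largest of $|a|^2$, $|b|^2+2\lambda_1^2$, $|b|^2+2\lambda_2^2$ and, if $M$ is not a point, $\kappa$.

\begin{proposition}\label{adm}
If $\Ric<0$ and $(n-1)\Pi<-\Sc$, then $\mathsf S$ is admissible. A compact set of such parameters gives a compact family.
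\end{proposition}

\pf Scale so that $\Sc=-n(n-1)$; then $\Pi<n$. Let $g_r$ rescale each basis vector, and the factor $M$, with logarithmic derivatives $u_*$. Each $g_r$ is again of the above form. We solve
$$
u_*'+Hu_*=n+\Ric_*,\qquad u_*(0)=0,
$$
where $H$ is the sum of the $u_*$ with multiplicities. These are the tangential Einstein equations. The constraints hold at $r=0$, and so for all $r$ by the Bianchi identity. The solution is even in $r$.

Call those of $|a|$, $|b|$, $\lambda_1$, $\lambda_2$, $\sqrt\kappa$ that are non-zero the \emph{strengths} of $g_r$. Their logarithmic derivatives are $-v$, where $v$ is respectively
$$
u_S,\qquad u_T,\qquad u_T+u_1-u_2,\qquad u_T-u_1+u_2,\qquad u_M .
$$
Each $v$ satisfies $v'+Hv=n-P$, where $-P$ is the same combination of the $\Ric_*$. In each case $P\leq\Pi(g_r)$. For instance, if $\lambda_1\neq0$ then $a_0+a_1-a_2=0$, and by \eqref{ricci} the third combination gives
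$$
P=|b|^2+2\lambda_1^2-\tfrac12(\lambda_1-\lambda_2)^2 .
$$
The function $\Pi$ is monotone in the strengths. So $v'+Hv\geq n-\Pi(g_0)>0$ for as long as no strength exceeds its initial value. Therefore every $v$ is positive for $r>0$, and all strengths decrease.

It follows that $-n(n-1)\leq\Sc(g_r)\leq0$. The constraints give
$$
H'=n^2+\Sc(g_r)-H^2,\qquad |A|^2=H^2-n(n-1)-\Sc(g_r).
$$
Thus $0\leq H\leq n$ and $|A|\leq n$, and the solution exists for all $r\geq0$. Each $v$ is bounded below by a positive constant for $r\geq1$, so the curvature of $g_r$ decays exponentially. Then $H\to n$, and next $u_*\to1$, exponentially fast. So the curvature of $g_r$ is $O(e^{-2r})$. As $n>2$, the equations give $u_*=1+O(e^{-2r})$, with all derivatives. This is \eqref{ah}, and the estimates are locally uniform in the parameters.
\epf

\subsection{Inserting one geometry into another}
Fix a compact family $\cA$. For $\mathsf S,\mathsf S'\in\cA$ write $\mathsf S\rightsquigarrow\mathsf S'$ if the following holds. For all $\varepsilon$ and $R$, the metric of $\mathsf S$ can be changed on a compact set so that it is $\varepsilon$-modelled on $\cA$ and contains an isometric copy of the ball of radius $R$ in $\mathsf S'$.

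This relation is transitive, since a second change can be made well inside the ball provided by the first. It is also closed in $\mathsf S'$. Indeed, if $\mathsf S'_j\to\mathsf S'$ then balls of fixed radius converge smoothly, and we may interpolate between them.

Let $\mathsf G$ be a simply connected Lie group, and $\mathfrak d$ a commuting space of derivations of its Lie algebra. For a left-invariant metric $q$ on $\mathsf G$ and $D\in\mathfrak d$, let $\mathsf S(q,D)$ be $\RR\times\mathsf G\times M$ with the homogeneous metric $ds^2+(e^{sD})^*q+g_M$.

\begin{lemma}\label{insert}
Let $(q_\theta,D_\theta)$, $0\leq\theta\leq1$, be a smooth path with all $\mathsf S(q_\theta,D_\theta)$ in $\cA$. Then $\mathsf S(q_0,D_0)\rightsquigarrow\mathsf S(q_1,D_1)$.
\end{lemma}

\pf Let $\phi:\RR\to[0,1]$ be supported in $[0,3]$ and equal to $1$ on $[1,2]$. Let $\zeta:\RR\to[0,1]$ equal $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. Let $\chi:\mathsf G\times M\to[0,1]$ have compact support. For $L'\gg L\gg1$ put
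$$
\theta(s,x)=\phi(s/L)\chi(x),\qquad
\Psi(s,x)=sD_0+\zeta(s/L')\int_0^s\big(D_{\theta(s',x)}-D_0\big)\,ds' ,
$$
and consider the metric $ds^2+(e^\Psi)^*q_\theta+g_M$. Outside a compact set it is $\mathsf S(q_0,D_0)$.

Given $L$ and $L'$, the left-invariant metrics $(e^\Psi)^*q_\theta$ with $0\leq s\leq2L'$ range over a compact set. So we may choose $\chi$ equal to $1$ on a set as large as we like, and with derivatives as small as we like for all these metrics. We have $\partial_s\theta=O(1/L)$ and $\partial_s\Psi=D_\theta+O(L/L')$, and the higher derivatives are similarly small. Moreover $e^\Psi$ is an automorphism commuting with $\mathfrak d$. Apply $e^{-\Psi}$ to a $q_\theta$-orthonormal basis. In the resulting frame, the structure functions are those of $\mathsf S(q_\theta,D_\theta)$, up to errors that are small with all derivatives. So the metric is $\varepsilon$-modelled on $\cA$. Where $L\leq s\leq2L$ and $\chi=1$, it is isometric to $\mathsf S(q_1,D_1)$.
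\epf

\begin{theorem}\label{merge}
Let $\mathsf S$ be an $n$-dimensional Einstein product of hyperbolic spaces. There is a compact family $\cA$ of admissible metrics in which $\mathsf S\rightsquigarrow\HH^n$.
\end{theorem}

\pf By transitivity it suffices to pass from $\HH^{l_1+1}\times\HH^{l_2+1}\times M$ to $\HH^{l+2}\times M$, where $l=l_1+l_2$. We keep $\kappa=1$, $|a|=1$ and $|b|^2+2\lambda_j^2\leq1$ throughout. Then $\Pi=1$, and the inequality in Proposition \ref{adm} becomes
\begin{equation}\label{crit}
\bar a^2+|b|^2+\tfrac12(\lambda_1+\lambda_2)^2>l .
\end{equation}

In horospherical coordinates the product of the first two factors is $\RR^2\ltimes\RR^l$. The plane $\RR^2$ acts with the orthogonal weights $e_1/\sqrt{l_1}$ and $e_2/\sqrt{l_2}$, of multiplicities $l_1$ and $l_2$. Let $S$ be the unit vector along the sum of the weights, and let $T$ be a unit vector orthogonal to it. Then $S$ acts on $\RR^l$ as the scalar $l^{-1/2}$, and $T$ acts with trace zero and with different eigenvalues on the two factors. Take one direction from each factor, and let $X_1,X_2$ be their normalised sum and difference. With a suitable sign of $T$ we are in case (I), with
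$$
\lambda_1=\lambda_2=\lambda>0,\qquad |b|^2+2\lambda^2=1,\qquad \bar a^2=l .
$$
We now make four deformations. In each, $\mathsf G$ is the group generated by $T,X_1,\dots,X_l$, and $\mathfrak d$ is the space of its diagonal derivations.

(1) Declare $\theta T$ and $\theta X_2$ to be unit vectors, and let $\theta$ decrease from $1$ to $0$. The parameters become $\theta b$, $\lambda_1=\lambda$ and $\lambda_2=\theta^2\lambda$. The left side of \eqref{crit} is at least $l+\frac12\lambda^2$. In the limit $b=0$ and $\lambda_2=0$, so $\mathsf G$ becomes the product of a Heisenberg group and $\RR^{l-2}$.

(2) Take $a$ proportional to $(e,1,1+e,1,\dots,1)$, with $e$ increasing from $0$ to $\frac12$. We are in case (II), and
$$
\bar a^2=\frac{(l+2e)^2}{l+2e+2e^2}=l+\frac{2le(1-e)+4e^2}{l+2e+2e^2}.
$$
So \eqref{crit} holds, and at $e=\frac12$ we have $\bar a^2>l$.

(3) Rescale $X_2$ so that $\lambda_1$ tends to $0$. Then \eqref{crit} still holds, and in the limit $\mathsf G$ is abelian.

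(4) Move $a$ along a straight segment to a multiple of $(1,\dots,1)$, keeping it normalised. The cone $\{\bar a>\sqrt l\,|a|\}$ is convex, so \eqref{crit} holds. The endpoint is $\HH^{l+2}\times M$.

The Ricci curvature is negative throughout. By \eqref{ricci} only $\Ric_2$ needs comment. In steps (1)--(3), $a_2$ is the largest entry of $a$, so $a_2\bar a\geq|a|^2=1$, whereas $\frac12\lambda_1^2\leq\frac14$. Hence the four paths, with their endpoints, form a compact admissible family. Lemma \ref{insert} applies to steps (2) and (4), and to every proper initial segment of steps (1) and (3). Since $\rightsquigarrow$ is closed and transitive, we are done.
\epf

\section{Closed necks and the construction}\label{closed}

\subsection{Quotients with large balls}
Brock and Dunfield \cite{BD} construct closed hyperbolic integral homology $3$-spheres containing embedded balls of arbitrarily large radius. We need substitutes in dimensions four and five.

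\begin{lemma}\label{quot}
For every $R$ there are closed spin manifolds $Z^4$ and $Z^5$, covered by $\HH^2\times\HH^2$ and $\HH^3\times\HH^2$ respectively, which have $H_1(\,\cdot\,;\ZZ)=0$ and contain an embedded ball of radius $R$.
\end{lemma}

\pf Let $\Gamma_2$ be the orientation-preserving $(3,5,7)$ triangle group. Let $\Gamma_1$ be the $(11,13,17)$ triangle group for $Z^4$, and the fundamental group of a fixed hyperbolic homology sphere for $Z^5$. These groups are perfect. They have no $2$-torsion, so they lift to $SL_2(\RR)$ or $SL_2(\mathbb C)$ \cite{Cu}. Let $F_j\subset\Gamma_j$ be the finite set of non-trivial elements that move a base point by at most $2R$.

The matrix entries generate a finitely generated ring. After inverting any finite set of its non-zero elements, this ring maps onto $\mathbb F_q$ for infinitely many primes $q$. So for arbitrarily large $q$ there are homomorphisms $\pi_j:\Gamma_j\to G=SL_2(\mathbb F_q)$ under which any prescribed finite sets of non-trivial elements have non-central images. We include in these sets $F_j$, and representatives of the conjugacy classes of non-trivial torsion elements. By Dickson's classification, every proper subgroup of $G$ satisfies the law $[[x^{120},y^{120}],[z^{120},w^{120}]]=1$. The group $\Gamma_j$ does not, as it contains a free group. Including a non-trivial value of this word makes $\pi_j$ surjective. Non-central elements of $G$ have centralisers of order at most $2q$. So for large $q$ we can conjugate $\pi_2$ to make $\pi_1(F_1)$ and $\pi_2(F_2)$ disjoint.

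Put $\Gamma=\{(\gamma_1,\gamma_2):\pi_1\gamma_1=\pi_2\gamma_2\}$. This is a cocompact lattice. It is torsion-free, since the $\pi_j$ preserve the orders of torsion elements, and these orders are coprime for $j=1$ and $j=2$. No non-trivial element moves the base point by at most $2R$. The lifts to $SL_2$ give the quotient a spin structure.

Let $K_j=\ker\pi_j$, and recall that $H_1(G)=H_2(G)=0$ for $q\geq5$. The five-term exact sequence for $K_j\subset\Gamma_j$ shows that the coinvariants of $H_1(K_j)$ vanish. The same sequence for $K_1\times K_2\subset\Gamma$ then gives $H_1(\Gamma)=0$.
\epf

\subsection{Embeddings}
Call a closed connected $n$-manifold \emph{good} if it embeds in $S^{n+1}$ with both complementary regions simply connected.

\begin{lemma}\label{good}
Let $n\geq4$. If $N^n$ embeds in a homology $(n+1)$-sphere and $H_1(N)=0$, then $N$ is good.
\end{lemma}

\pf This is Kervaire's argument \cite{Ke}, performed away from $N$. The complementary regions are spin, and have $H_1=0$ by Mayer--Vietoris. Kill their fundamental groups by spin surgeries on interior circles. The new ambient manifold is simply connected, and its reduced homology is free and lies in degrees $2$, $n-1$ and $n+1$. Each circle bounded a surface in its own region, and the capped surfaces give a basis of $H_2$. The regions are now simply connected and spin, of dimension at least five. So this basis is represented by disjoint $2$-spheres in them with trivial normal bundles. Surgery on these spheres keeps the regions simply connected and gives a homotopy sphere. Take the connected sum with its inverse inside one region.
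\epf

\begin{proposition}\label{necks}
For $n\geq4$ and every $R$ there is a good $n$-manifold which is covered by an Einstein product of copies of $\HH^2$ and $\HH^3$, and which contains an embedded ball of radius $R$. The product can be taken independent of $R$.
\end{proposition}

\pf Let $Y$ be a hyperbolic homology sphere from \cite{BD} containing a ball of radius $R$.

\emph{The case $n=4$} (cf.\ \cite{Co}). The manifold $Z=Z^4$ is spin, and its signature is zero since it is locally a product of surfaces. So $H_2(Z)=\Lambda_+\oplus\Lambda_-$ with both summands isotropic. Attach $2$-handles with spin framings to $Z\times[0,1]$ to kill $\pi_1$. This gives a simply connected cobordism $C$ from $Z$ to $Z_1$. Since $H_1(Z)=0$, we have an orthogonal sum $H_2(Z_1)=H_2(Z)\oplus(U\oplus U')$, where $U$ and $U'$ are isotropic and $U$ is spanned by the belt spheres. Also $H_2(C)=H_2(Z_1)/U$.

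By Wall's theorems \cite{Wa1,Wa2}, after adding trivial handles we may assume that $Z_1$ is a connected sum of copies of $S^2\times S^2$, and that all automorphisms of its intersection form come from diffeomorphisms. So $Z_1$ bounds boundary sums $V_\pm$ of copies of $S^2\times D^3$ in which exactly $\Lambda_\pm\oplus U'$ dies. Then $C\cup V_\pm$ is simply connected, with $H_2=H_2(Z)/\Lambda_\pm$. By Mayer--Vietoris, the union of these two manifolds along $Z$ is a homology sphere.

\emph{The cases $n=5,6$.} Take $Z=Z^5$ or $Z=Y\times Y$. As $\pi_1(Z)$ is perfect and $n\geq5$, the plus construction gives a homology cobordism $C$ from $Z$ to a simply connected spin manifold $Z'$. We use Smale's classification \cite{Sm}. For $n=6$, $Z'$ is $2$-connected, so it is $S^3\times S^3$. For $n=5$, $Z'$ is determined by $H_2(Z')$, which has the form $\ZZ^r\oplus T\oplus T$ with $T$ finite. It is therefore the boundary of a regular neighbourhood in $\RR^6$ of a wedge of $2$-spheres and complexes $S^2\cup e^3$. In either case $Z'\subset S^{n+1}$. Cut along $Z'$ and insert two copies of $C$, glued along $Z$. This embeds $Z$ in a homology sphere.

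By Lemma \ref{good}, the manifolds in these three cases are good.

\emph{The case $n\geq7$.} Write $n$ as a sum of $3$'s, $4$'s and $5$'s, not all equal to $3$. Take the corresponding product of copies of $Y$, $Z^4$ and $Z^5$. Each factor embeds in Euclidean space in codimension two with trivial normal bundle; for $Y$ this is due to Hirsch \cite{Hi}. Suppose $N'\subset\RR^{j+1}$ is a hypersurface, with $j\geq1$, and $N''$ is such a factor. Then $N''\times N'\subset N''\times\RR^{j+1}$ is a hypersurface in an open subset of Euclidean space. Starting from $Z^4$ or $Z^5$, we see by induction that the product is a hypersurface. It has $H_1=0$, so Lemma \ref{good} applies.
\epf

\begin{lemma}\label{cancel}
Let $N^n$ be good, and let $N^\circ$ be $N$ with an open ball removed. Then $D^n\times[-1,1]$ is obtained from $N^\circ\times[-1,1]$ by attaching handles of index between $1$ and $n-1$, away from $\partial N^\circ\times[-1,1]$. The diffeomorphism is standard on $\partial N^\circ\times[-1,1]$.
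\end{lemma}

\pf Remove from $S^{n+1}$ the product of the ball with a normal interval. What remains is $D^n\times[-1,1]$, and it contains $N^\circ$ with boundary $S^{n-1}\times\{0\}$. On each side of $N^\circ$ lies a simply connected cobordism, trivial along the boundary, from a disc to $N^\circ$. Its dimension is at least five. So it has a handle decomposition on the disc with no handles of index $0$, $1$ or $n+1$ \cite{Wa3}. Turn this decomposition upside down.
\epf

\subsection{A global statement}
We prove slightly more than Theorem \ref{main}.

\begin{theorem}\label{final}
Every compact connected manifold of dimension $d\geq5$ with non-empty boundary carries an unobstructed PE structure.
\end{theorem}

\pf Such a manifold has a handle decomposition with one $0$-handle and no $d$-handles. The hyperbolic ball is unobstructed, and Proposition \ref{low} deals with handles of index at most $n-1$. It remains to attach an $n$-handle to an unobstructed $X$.

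Form the prepared funnel along the attaching sphere $S^{n-1}$, with parameters $T_i\to\infty$. Let $\mathsf S$ be the product in Proposition \ref{necks}, and let $\cA$ be the family from Theorem \ref{merge}. Change $\mathsf S$ on a compact set so that it is $1/i$-modelled on $\cA$ and contains a ball of $\HH^n$ of radius $5T_i$, measured in curvature $-1$. By Proposition \ref{necks}, a large neighbourhood of this compact set embeds in a good quotient $N_i$ of $\mathsf S$. Give $N_i$ the changed metric, and multiply it by $-\Sc/n(n-1)$. This factor is bounded above and below, and its derivatives tend to zero. So $N_i$ is $o(1)$-modelled on the normalised family, and it contains a ball of curvature $-1$ and radius $5T_i$.

Let $W_i=N_i\times[-1,1]$ be the wall given by Theorem \ref{wall}. Let $t+\log2$ be the distance from the centre of the ball. For $t\leq4T_i$ the structure on $W_i$ is
$$
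\si^{-2}\big(dt^2+\sinh^2(t+\log2)\,g_{S^{n-1}}+g_{S^1_+}\big).
$$
Near $t=2T_i$ this agrees with the prepared funnel up to $o(1)$. Remove $\{t<2T_i\}$ from $W_i$, and join the rest to the prepared funnel by a cut-off on $2T_i\leq t\leq2T_i+1$. We get a uniform sequence with $E\to0$ on
$$
X_i=X\cup_{S^{n-1}\times[-1,1]}\big(N_i^\circ\times[-1,1]\big).
$$
Apply Proposition \ref{patch}, with $U_i=\{T_0<t<4T_i\}$ and with $V_i$ the part of $W_i$ beyond $t=3T_i$. For some $i$, then, $X_i$ carries an unobstructed PE structure.

By Lemma \ref{cancel}, the union of $X$ and the $n$-handle is obtained from $X_i$ by attaching finitely many handles of index between $1$ and $n-1$. Proposition \ref{low} completes the proof.
\epf

Theorem \ref{main} follows by the regularity theorem of \cite{BH}. Parts (1) and (2) of Corollary \ref{cor} are immediate. For (3), note that a null-cobordism can be made connected by interior connected sums.

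\medskip
\noindent{\bf Remark:} The hypothesis $d\geq5$ is essential to the method. The deformation in Section \ref{deform} needs a neck of dimension at least four, and Lemmas \ref{good} and \ref{cancel} use surgery in dimension at least five. For $d=3$ the conclusion is false. A PE $3$-manifold is hyperbolic, and so it cannot be $S^2\times[0,1]$.

\end{document}
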